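\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{proposition}[thm]{Proposition}
\newtheorem{corollary}[thm]{Corollary}
\newtheorem{fact}[thm]{Fact}
\theoremstyle{definition}
\newtheorem{qn}{Question}
\newcommand{\F}{\mathcal{F}}
\newcommand{\R}{\mathsf{R}}
\newcommand{\Sk}{\mathsf{S}}
\newcommand{\D}{\mathsf{D}}
\newcommand{\dist}{\mathsf{dist}}

\title{The Communication Complexity of First-Order Queries\\ in Hereditary Graph Classes}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Two players each hold a vertex of a known $n$-vertex graph and wish to evaluate a first-order
formula on the pair, for instance to decide whether their vertices are within distance $r$. Esperet,
Harms and Kupavskii characterized the monotone classes on which this has constant randomized cost. We
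determine the cost, at every order of growth, for all hereditary classes. Up to constant factors and
a change of formula, it is the logarithm of the neighborhood complexity on monadically stable
classes, the same quantity plus $\log\log n$ on the other monadically dependent classes, and $\log n$
on all remaining classes.

In particular, all first-order queries have cost $o(\log n)$ exactly on the monadically dependent
classes. They have constant cost exactly on the classes of structurally bounded expansion, which
answers a question of Esperet, Harms and Kupavskii. For distance $r$ in $K_t$-minor-free graphs, we
reduce the cost from $O(r^{t-1}\log r)$ to $O(t\log(tr))$, which is optimal for large $r$.
\end{abstract}

\section{Introduction}

Alice and Bob know a graph $G$ on $n$ vertices and share a source of randomness. Alice receives a
vertex $x$, Bob receives a vertex $y$, and they must decide some property of the pair with
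probability at least $2/3$. Sending $x$ takes $\lceil\log n\rceil$ bits. How much can be saved depends
on the structure of $G$, as adjacency already shows:
\begin{enumerate}
\item In forests the problem reduces to \textsc{Equality}, and costs $O(1)$.
\item In half-graphs it is \textsc{Greater-Than}, and costs $\Theta(\log\log n)$.
\item In arbitrary graphs it costs $\Theta(\log n)$.
\end{enumerate}
We consider every property that can be written as a first-order formula $\varphi(x,y)$ using the edge
relation and vertex colors. Examples are $\dist(x,y)\le r$ and the existence of a red common neighbor.
A class of graphs is \emph{hereditary} if it is closed under induced subgraphs, and \emph{monotone} if
it is closed under all subgraphs.

We show that on hereditary classes, first-order queries can be expensive for only two reasons: the
class contains half-graphs, or some formula can define all subgraphs of a dense graph. These two
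obstructions account for the cost up to a constant factor.

\subsection{Motivation and Related Work}

Harms, Wild and Zamaraev \cite{HWZ22} connected constant-cost communication to \emph{sketches}, which
are short random vertex labels from which a query can be answered without access to the graph. They
showed that stable classes of bounded twin-width have constant-size sketches for all first-order
formulas. Esperet, Harms and Kupavskii \cite{EHK22} extended this to classes of \emph{structurally
bounded expansion}, meaning first-order transductions of classes of bounded expansion. They proved a
converse for monotone classes, and left the hereditary case open.

\begin{qn}[\cite{EHK22}]\label{q:const}
If a hereditary class has constant-size sketches for every first-order formula, must it have
structurally bounded expansion?
\end{qn}

Constant cost is one end of the range. Much larger families, namely the monadically stable and the
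monadically dependent classes, have adjacency labels of $n^{o(1)}$ bits \cite{DEM24,DMM26}. Such labels
do not improve on the trivial protocol, so the rest of the range needs other methods.

\begin{qn}\label{q:growth}
What determines the cost when it is not constant? When is it $o(\log n)$?
\end{qn}

There is also the dependence on the formula. For distance $r$ in $K_t$-minor-free graphs, the sketches
of \cite{EHK22} give protocols of cost $O(r^{t-1}\log r)$ for fixed $t$.

\begin{qn}\label{q:radius}
What is the true cost of small distances in minor-free graphs?
\end{qn}

\subsection{Our Results}

We answer all three questions. Formal definitions are in Section~\ref{sec:prelim}.

\subsubsection{First-Order Queries}

The \emph{neighborhood complexity} $\nu(M)$ of a Boolean matrix is the least $\nu\ge1$ such that the
rows have at most $\nu|A|$ distinct restrictions to any nonempty set $A$ of columns, and likewise with
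rows and columns exchanged. A formula $\varphi$ defines a Boolean matrix on each colored graph. Given
a class $\F$, write $\R_\varphi(n)$, $\Sk_\varphi(n)$ and $\nu_\varphi(n)$ for the communication cost,
sketch size and neighborhood complexity of these matrices, in the worst case over graphs of $\F$ with
at most $n$ vertices.

\begin{thm}\label{thm:main}
Let $\F$ be a hereditary class.
\begin{enumerate}
\item If $\F$ is monadically stable, then for every formula $\varphi$ there are a formula $\psi$ and a
constant $C$ such that, for all $n\ge2$,
\[
\R_\varphi(n)\le C\log\bigl(2\nu_\varphi(n)\bigr)
\qquad\text{and}\qquad
\Sk_\psi(n)\ge \nu_\varphi(n)^{1/C}/C .
\]
\item If $\F$ is monadically dependent but not monadically stable, the same holds with
$\nu_\varphi(n)\log n$ in place of $\nu_\varphi(n)$.
\item If $\F$ is not monadically dependent, there are $\psi$ and $C$ with $\Sk_\psi(n)\ge n^{1/C}/C$.
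\end{enumerate}
\end{thm}

We always have $\R_\psi\ge\log\Sk_\psi-O(1)$, so in each case the bounds match. The theorem therefore
determines the communication cost up to a constant factor and the sketch size up to a polynomial, in
both cases up to a change of formula. It also shows that interaction saves an exponential over
sketching on every hereditary class.

Two recent structural theorems \cite{DGP26,DMM26} let us name the extreme cases.

\begin{corollary}\label{cor:main}
Let $\F$ be a hereditary class.
\begin{enumerate}
\item All first-order formulas have constant-size sketches on $\F$ if and only if $\F$ has
structurally bounded expansion.
\item All first-order formulas have cost $o(\log n)$ on $\F$ if and only if $\F$ is monadically
dependent.
\end{enumerate}
\end{corollary}

For another example, a class of bounded twin-width or bounded merge-width has every $\nu_\varphi$
bounded (see \cite{DGP26}). All its first-order queries therefore cost $O(\log\log n)$.

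The lower bound is proved in Section~\ref{sec:fo}. From large neighborhood complexity we extract a
dense graph whose subgraphs are all definable. Reducing a dimension one definable function at a time
is in the spirit of the proofs of almost linear neighborhood complexity \cite{DEM24,DMM26}. Those
results allow a loss of $n^{o(1)}$, whereas we need a loss independent of $n$.

\subsubsection{Protocols for General Matrices}

The upper bounds involve no logic. The \emph{crossing number} $\kappa(M)$ is the least $k$ such that,
in some order of the rows, every column changes value at most $k$ times. Let $\ell(M)$ be the larger
of the Littlestone dimensions of the rows and of the columns.

\begin{thm}\label{thm:matrix}
Let $M$ be a Boolean matrix with at most $n$ rows and columns, and with parameters $\kappa,\ell,\nu$.
Then
\[
\R(M)=O\bigl(\log(\kappa\ell)\bigr)
\qquad\text{and}\qquad
\kappa=O(\nu^3)\cdot\min\{\log n,\,2^{O(\ell)}\}.
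\]
Consequently $\R(M)=O(\log\nu+\min\{\ell,\log\log n\})$.
\end{thm}

The main tool is Lemma~\ref{lem:search}: if Alice holds a path in a tree and Bob holds a subtree with
$s$ nodes, then $O(\log s)$ bits suffice to find where the path leaves the subtree. Direct binary
search multiplies two logarithms, as in the protocol of \cite{BEG18} for longest common prefixes among
several strings. Removing this product is what makes Theorem~\ref{thm:main} tight.

Orders of small crossing number go back to Welzl \cite{Wel88}. Ours comes from the elimination
procedure that Dreier, Gajarsk\'y and Pilipczuk \cite{DGP26} use to build neighborhood covers.

\subsubsection{Small Distances}

Let $\D_r(n)$ be the worst-case cost of deciding $\dist(x,y)\le i$, over all $i\le r$ and all graphs of
$\F$ with at most $n$ vertices. Let $\nabla_r(n)$ be the largest average degree of a depth-$r$
topological minor of such a graph.

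\begin{thm}\label{thm:monotone}
Let $\F$ be monotone. For every $r$ there are constants $r'$ and $C$ such that
\[
\D_r(n)\le C\log\bigl(2+\nabla_{r'}(n)\bigr)
\qquad\text{and}\qquad
\D_{2r+1}(n)\ge\log\nabla_r(n)-C .
\]
In particular, $\D_r(n)=o(\log n)$ for all $r$ if and only if $\F$ is nowhere dense.
\end{thm}

When each $\nabla_r$ is bounded, this is the characterization by bounded expansion from \cite{EHK22}.

\begin{thm}\label{thm:minor}
On $K_t$-minor-free graphs, $t\ge4$, we have $\D_r(n)=O(t\log(tr))$ for all $n$. For $t$ sufficiently
large and $r$ large in terms of $t$, some $K_t$-minor-free graph requires $\Omega(t\log r)$ bits. On
planar graphs the worst-case cost is $\Theta(\log r)$.
\end{thm}

The upper bound is new. The lower bounds follow directly from constructions of Soko{\l}owski
\cite{Sok21}.

\subsection{Discussion and Open Problems}

In Theorem~\ref{thm:main} the formula $\psi$ is generally different from $\varphi$, and this cannot be
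avoided. Adjacency in hypercubes has constant cost (see \cite{HWZ22}), although their neighborhood
complexity is unbounded. So our results do not characterize the hereditary classes in which
\emph{adjacency alone} has constant cost. That question from \cite{HWZ22,EHK22} is not settled here.

We also do not know whether $\R(M)=O(\log(\nu\ell))$ for every matrix. By Theorem~\ref{thm:matrix}, it
would suffice to bound $\kappa$ by a polynomial in $\nu$ and $\ell$.

\section{Preliminaries}\label{sec:prelim}

\subsection{Notation}

Logarithms are in base 2. Inside $O(\cdot)$, we read $\log z$ as $\max\{1,\log z\}$. The \emph{trace}
of a row on a set $A$ of columns is its restriction to $A$, and symmetrically for columns. A
\emph{half-graph of order $h$} is an $h\times h$ submatrix which, for some order of its rows and
columns, has a 1 in position $(i,j)$ exactly when $i\le j$.

A \emph{colored graph} is a graph with finitely many unary predicates. For a formula $\varphi(x,y)$,
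the matrix $M_\varphi(G)$ records the pairs of vertices satisfying $\varphi$. All maxima over a class
$\F$ range over all colorings of its graphs.

\subsection{Protocols and Sketches}

$\R(M)$ is the cost of the best public-coin protocol for $M$ with error at most $1/3$, where both
players know $M$.

A family of matrices indexed by vertices has \emph{sketches of size $s\ge1$} if there is a single
decoder with the following property. For each matrix $M$ in the family there is a random assignment of
$s$-bit labels to the vertices such that, for all $x,y$, the decoder returns $M(x,y)$ from the labels
of $x$ and $y$ with probability at least $2/3$.

\begin{fact}\label{fact:transcript}
If every matrix of a family has $\R(M)\le c$, then the family has sketches of size $O(2^c)$.
\end{fact}

\begin{proof}
Pad the transcripts to a common length, with the output as the last bit, and sample the public coins.
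Label a vertex by two sets: the transcripts consistent with it as Alice's input, and those consistent
with it as Bob's. Exactly one transcript is consistent with both inputs, and the decoder returns its
last bit.
\end{proof}

We use two known lower bounds.

\begin{fact}[{\cite[Lemma 3.3]{EHK22}}]\label{fact:degree}
If $H$ has minimum degree $\Delta$, then adjacency sketches for the family of spanning subgraphs of
$H$ have size $\Omega(\Delta)$.
\end{fact}

\begin{fact}[\cite{MNSW98}]\label{fact:gt}
A half-graph of order $h$ has one-way randomized cost $\Omega(\log h)$. Hence a matrix containing one
needs sketches of size $\Omega(\log h)$.
\end{fact}

\subsection{Dimensions and Classes}

A set of rows \emph{shatters} a set $A$ of columns if it has all $2^{|A|}$ traces on $A$. Its
\emph{VC dimension} is the largest size of a shattered set. Its \emph{Littlestone dimension} is the
largest depth of a complete binary decision tree, querying columns, in which every leaf is reached by
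one of the rows. The same terms apply to sets of columns. Note that $\ell(M)\le\log n$.

\begin{fact}[\cite{HLW94}]\label{fact:hlw}
Consider a set of Boolean vectors of VC dimension at most $d$.
\begin{enumerate}
\item Among any $N$ distinct vectors of the set, at most $dN$ pairs differ in exactly one coordinate.
\item There is a rule which, for any vector of the set and $s$ independent identically distributed
coordinates, predicts the value at the last coordinate from the values at the others with error
probability at most $d/s$.
\end{enumerate}
\end{fact}

\begin{fact}[Sauer--Shelah; see \cite{BPS09} for trees]\label{fact:sauer}
A set of VC dimension $d$ has at most $(m+1)^d$ traces on $m$ coordinates. A set of Littlestone
dimension at most $\ell$, where $\ell\ge1$, reaches at most $(em/\ell)^\ell$ leaves of any decision
tree of depth $m\ge\ell$.
\end{fact}

A class $\F$ is \emph{monadically dependent} if, for every $\varphi$, the matrices $M_\varphi(G)$ with
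$G\in\F$ have bounded VC dimension. It is \emph{monadically stable} if, for every $\varphi$, they
contain only half-graphs of bounded order. In the latter case they also have bounded $\ell$
\cite{Hod81}. Both properties are preserved by transductions. For nowhere denseness, topological
minors and coloring numbers we follow \cite{NO12}.

\section{Protocols for General Matrices}\label{sec:matrix}

Theorem~\ref{thm:matrix} is the combination of Propositions~\ref{prop:protocol}
and~\ref{prop:crossing} below, together with $\ell\le\log n$. We begin with the search procedure used
in all of our protocols.

\subsection{Searching in a Tree}

Every node counts as its own ancestor.

\begin{lemma}\label{lem:search}
Let $T$ be a finite rooted tree known to both players. Alice holds a node $x$. Bob holds a set $S$ of
at most $s$ nodes that contains the root and is closed under ancestors. With $O(\log s)$ bits of
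communication, Bob can find the deepest ancestor of $x$ in $S$ with probability at least $4/5$.
\end{lemma}

As in the Bayesian approach to noisy binary search \cite{BH08}, Bob asks questions that reduce the
entropy of the answer. The additional difficulty is that Alice does not know Bob's posterior, so he
must pay to tell her what to answer. A martingale argument bounds this cost.

\begin{proof}
By the minimax principle, it suffices to give a protocol for each distribution of $(x,S)$. Let $c$ be
the node that Bob seeks. Its depth is less than $s$.

\emph{Queries.} In a query at depth $m$, the public coins assign a fresh uniform bit $g(v)$ to every
node $v$ of depth $m$. Alice sends the bit of her ancestor at depth $m$, or a fresh uniform bit if she
has no such ancestor. Bob looks only at her answer and at $g|_S$.

If $c$ has depth at least $m$, the answer is the bit of the ancestor of $c$ at depth $m$. Otherwise the
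answer is uniform and independent of $g|_S$. Thus the law of Bob's observation depends on $x$ only
through $c$.

Let $\pi$ be the posterior distribution of $c$ given everything Bob has looked at. For a node $v$, let
$\pi_v$ be the probability that $v$ is an ancestor of $c$. Let $p(m)$ and $q(m)$ be the sum and the
maximum of $\pi_v$ over the nodes of depth $m$. Given $g|_S$, the answer is 0 with probability
$(1+b)/2$, where $b=\sum_v(-1)^{g(v)}\pi_v$. Its entropy is therefore at least $1-b^2$, which has
expectation $1-\sum_v\pi_v^2$. Given also $c$, its average entropy is $1-p(m)$. So the query reduces
the entropy of $\pi$, in expectation, by at least
\begin{equation}\label{eq:gain}
p(m)-\sum_v\pi_v^2\;\ge\;p(m)\bigl(1-q(m)\bigr)\;\ge\;p(m)\bigl(1-p(m)\bigr).
\end{equation}

\emph{The protocol.} Let $j=\lceil\log s\rceil$, and consider the binary tree of dyadic intervals of
$\{0,\dots,2^j-1\}$. The \emph{mass} of an interval is the posterior probability that it contains the
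depth of $c$. Bob keeps a pointer to an interval $I$, initially the whole range, and repeats the
following steps.
\begin{enumerate}
\item If some node has posterior probability at least $0.9$, output it and stop.
\item While $I$ has mass less than $0.6$, move to its parent. Then, while a child of $I$ has mass at
least $0.9$, move to that child. Announce each move with $O(1)$ bits.
\item Write $I=[a,b)$. Make a query at $a$, at $b$, or (if $|I|>1$) at the midpoint, whichever
maximizes $p(1-q)$. Announce this choice with $O(1)$ bits.
\end{enumerate}

\emph{Counting queries.} We claim that each query has $p(1-q)\ge0.05\cdot0.95$. By \eqref{eq:gain},
this holds if one of the candidate depths has $p\in[0.05,0.95]$. Suppose that none does. Since $I$ has
mass at least $0.6$, we get $p(a)>0.95$ and $p(b)<0.05$. If $|I|>1$, then the value of $p$ at the
midpoint gives one child of $I$ mass more than $0.9$, which step 2 excludes. So $I=\{a\}$. No node has
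probability $0.9$, hence $q(a)<0.9+p(a+1)<0.95$, and the claim follows.

The initial entropy is at most $\log s$. The expected number of queries is therefore at most
$22\log s$.

\emph{Counting moves.} Condition on $S$ and fix a dyadic interval $J$. Its mass is a nonnegative
martingale, with initial value $m_J$ say. The pointer enters $J$ from above only when the mass is at
least $0.9$, and leaves it upwards only when the mass is below $0.6$. By the maximal inequality, a
first entry occurs with probability at most $m_J/0.9$. After each exit, another entry occurs with
probability at most $2/3$. So the expected number of entries is at most $4m_J$.

The numbers $m_J$ sum to 1 on each level. Hence there are at most $4j$ downward moves in expectation,
and there are no more upward moves than downward ones.

The expected cost is thus $O(\log s)$, and the error probability is at most $0.1$. Aborting at ten
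times the bound on the expected cost gives error at most $0.2$.
\end{proof}

\subsection{Small Crossing Number Implies Low Cost}

\begin{proposition}\label{prop:protocol}
$\R(M)=O(\log(\kappa\ell))$.
\end{proposition}

\begin{proof}
Fix an order of the rows witnessing $\kappa$. We build a tree whose nodes are intervals of rows, with
the set of all rows as its root. An interval of Littlestone dimension 0 consists of equal rows, and is
a leaf. An interval $J$ of dimension $a\ge1$ is cut greedily, from left to right, into maximal
intervals of dimension less than $a$. These are its children. There are at least two of them, and the
union of any two consecutive children has dimension $a$. The tree has height at most $\ell$.

Fix a column $y$ and an inner node $J$ of dimension $a$. A \emph{run} is a maximal subinterval of $J$
on which $y$ is constant. Call a run \emph{long} if it contains two children of $J$. It then contains
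two consecutive children, so it has dimension $a$. All long runs have the same value, since otherwise
querying $y$ first would show that $J$ has dimension $a+1$.

Let $b(J,y)$ be this value, or 0 if there is no long run. For a leaf $J$, let $b(J,y)$ be the value of
$y$ on $J$. In either case, if $y$ is constant on $J$ then $b(J,y)$ is that constant.

Let $S_y$ consist of the root, the nodes on which $y$ is not constant, and the children $J'$ of such
nodes $J$ on which $y$ is constant with value different from $b(J,y)$. This set is closed under
ancestors.

On each level, $y$ is nonconstant on at most $\kappa$ nodes, and these nodes have at most $2\kappa$
runs in total. A child of the last kind lies in a run that is not long, and such a run contains at most
one child. Hence $|S_y|\le1+3\kappa(\ell+1)$.

Apply Lemma~\ref{lem:search} to $S_y$ and the leaf containing $x$. Bob obtains a node $c$, and
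$M(x,y)=b(c,y)$. Indeed, either $y$ is constant on $c$, or the child of $c$ containing $x$ lies outside
$S_y$, in which case $y$ has the constant value $b(c,y)$ on that child.
\end{proof}

\subsection{Small Neighborhood Complexity Implies Small Crossing Number}

We first record a case of Haussler's packing lemma \cite{Hau95}. We include the standard proof because
we need the dependence on $\nu$.

\begin{lemma}\label{lem:twins}
Let $A$ be a set of at least two columns, and group the rows into classes by their trace on $A$. Then
some two columns of $A$ differ on at most $K=16\nu^3$ classes.
\end{lemma}

\begin{proof}
There are $m\le\nu|A|$ classes. If $d$ is the VC dimension of the columns, then $d=0$ or
$2^d\le\nu d$, so $d\le2\nu$. Suppose that any two columns of $A$ differ on more than $K$ classes.

Let $s=\lfloor|A|/(2\nu)\rfloor+1$, and sample $s$ classes uniformly and independently. The columns of
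$A$ have at most $\max\{1,\nu(s-1)\}\le|A|/2$ traces on the first $s-1$ samples. Choose $y\in A$
uniformly, and then choose $y'\in A$ uniformly among the columns with the same trace as $y$. Then $y'$
is also uniform, and $y'\ne y$ with probability at least $1/2$.

So $y$ and $y'$ differ on the last sample with probability more than $K/(2m)$. When they do, the rule
of Fact~\ref{fact:hlw} errs on one of them. Thus $K/(2m)<2d/s$, which gives $K<8d\nu^2\le16\nu^3$, a
contradiction.
\end{proof}

The next lemma says that a family which is connected by small steps, but has large diameter, has large
Littlestone dimension. A transitivity property of near-twins plays the same role in \cite{DGP26}.

\begin{lemma}\label{lem:path}
Let $\mathcal B$ be a family of sets in which any two members are joined by a sequence of members with
consecutive Hamming distances at most $D$. Put $r_0=0$ and $r_{a+1}=5r_a+D$. Suppose that
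$B\in\mathcal B$ is at distance more than $r_a$ from some member. Then there is a decision tree of
depth $a$ in which at least $(3/2)^a$ leaves are reached by members within distance $r_a$ of $B$.
\end{lemma}

\begin{proof}
The case $a=0$ is trivial. For $a+1$, connectivity gives a member $B'$ whose distance from $B$ lies in
$(4r_a,4r_a+D]$. Apply induction to $B$ and to $B'$, and choose one member for each of the resulting
leaves.

Each chosen member disagrees with its center, $B$ or $B'$, on less than a quarter of
$B\triangle B'$. So at some $e\in B\triangle B'$, at least three quarters of the chosen members agree
with their center. Query $e$, and continue with the tree of the center that matches the answer. At
least $\frac34\cdot2\cdot(3/2)^a$ leaves are reached by chosen members, and all of these members are
within distance $5r_a+D$ of $B$.
\end{proof}

\begin{proposition}\label{prop:crossing}
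$\kappa=O(\nu^3)\cdot\min\{\log n,2^{O(\ell)}\}$.
\end{proposition}

\begin{proof}
We may assume $\ell\ge1$. Give each column weight 1. While at least two columns remain, apply
Lemma~\ref{lem:twins} to the remaining columns. Delete the lighter column of the resulting pair, make
the other its parent, and add the deleted weight to the parent. This gives a rooted tree on the
columns. Its height is at most $\log n$, because the weight at least doubles with each step towards the
root.

The classes of rows only merge as columns are deleted. We can therefore order the rows so that every
class, at every stage, is an interval. Let $\beta(y)$ be the set of positions at which the column $y$
changes value in this order. The root $y_0$ has $|\beta(y_0)|\le1$. A column differs from its parent on
a union of at most $K$ intervals, so their sets $\beta$ are at distance at most $2K$. Hence
$|\beta(y)|\le1+2K\log n$.

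For the other bound, apply Lemma~\ref{lem:path} to the sets $\beta(y)$, with $D=2K$ and $a=10\ell$.
Membership of a position in $\beta(y)$ is decided by querying two rows. If some $\beta(y)$ were at
distance more than $r_a$ from $\beta(y_0)$, the columns would reach $(3/2)^{10\ell}$ leaves of a
decision tree of depth $20\ell$. This contradicts Fact~\ref{fact:sauer}, since $(3/2)^{10}>20e$. So
$|\beta(y)|\le1+r_a\le1+K\,5^{10\ell}$.
\end{proof}

\section{First-Order Queries}\label{sec:fo}

We now prove the lower bound that matches Theorem~\ref{thm:matrix}, and deduce Theorem~\ref{thm:main}
and its corollary.

\subsection{Large Neighborhood Complexity Implies Large Sketches}

\begin{proposition}\label{prop:dense}
For every formula $\varphi$ and integer $d\ge1$ there are a constant $\nu_0$ and a formula $\psi$,
using additional unary predicates, with the following property. Suppose that the rows and the columns
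of $M=M_\varphi(G)$ have VC dimension at most $d$, and that $\nu=\nu(M)\ge\nu_0$. Then there is a graph
$H$ with $V(H)\subseteq V(G)$ and minimum degree at least $\nu^{1/(2d)}-1$, such that every spanning
subgraph of $H$ is defined on $V(H)$ by $\psi$, for some choice of the additional predicates.
\end{proposition}

The plan is to identify many rows by short tuples of definable functions with values in a small set.
Each function lowers the VC dimension. We stop as soon as a $1/\nu$ fraction of the columns is enough
to finish the identification. As a result only $O(\log\nu)$ scales are examined, and the loss does not
depend on $n$.

\begin{proof}
One extra predicate lets $\psi$ choose between $\varphi$ and its transpose. So we may assume that there
are a nonempty set $A$ of columns and a set $B$ of $\nu|A|$ rows with distinct traces on $A$. Put
$\lambda=2(1+\ln\nu)$. We call a function \emph{definable} if it is defined, with the help of additional
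predicates, by a formula depending only on $\varphi$ and $d$.

At stage $i\ge0$ we have sets $A_i\subseteq A$ and $B_i\subseteq B$, and definable functions
$f_1,\dots,f_i\colon B_i\to A$. A \emph{fiber} is a class of rows of $B_i$ with the same values of
$f_1,\dots,f_i$. We maintain two conditions:
\begin{enumerate}
\item[(a)] in each fiber, the traces on $A_i$ are distinct and have VC dimension at most $d-i$;
\item[(b)] $|B_i|\ge|B|/(48d^2\lambda)^i$.
\end{enumerate}
We start with $A_0=A$ and $B_0=B$. For $A'\subseteq A_i$, let $t(A')$ be the number of distinct pairs
(fiber, trace on $A'$) among the rows of $B_i$. By (a), $t(A_i)=|B_i|$.

\emph{Stopping rule.} We stop if some $A'\subseteq A_i$ has $|A'|\le|A|/\nu$ and $t(A')\ge|B_i|/2$.
This happens at stage $d$ at the latest, since the fibers are then singletons and $A'=\emptyset$
qualifies.

\emph{The next stage.} Suppose that we do not stop. We claim that some $A'\subseteq A_i$ satisfies
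\begin{equation}\label{eq:edges}
\sum_{a\in A'}\bigl(t(A')-t(A'\setminus\{a\})\bigr)\ge|B_i|/\lambda .
\end{equation}
Otherwise, start from $A_i$ and repeatedly delete the column whose removal decreases $t$ the least,
until $m=\lfloor|A|/\nu\rfloor$ columns remain. The total decrease is at most
\[
\frac{|B_i|}{\lambda}\sum_{j=m+1}^{|A|}\frac1j\;\le\;\frac{|B_i|}{\lambda}(1+\ln\nu)
\;=\;\frac{|B_i|}{2},
\]
so the stopping rule would apply.

Take $A'$ satisfying \eqref{eq:edges}, and choose one row of $B_i$ for each pair (fiber, trace on
$A'$). Join two chosen rows if they are in the same fiber and differ in exactly one column of $A'$.
Call this column the \emph{direction} of the edge. The number of edges is the left side of
\eqref{eq:edges}.

By Fact~\ref{fact:hlw}, the number $N$ of non-isolated vertices is at least $|B_i|/(d\lambda)$, and
their average degree is at most $2d$. So at least $N/2$ vertices have degree between 1 and $4d$. Put
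each vertex in a set $Z$ independently with probability $1/(4d)$. A vertex of degree between 1 and $4d$
has exactly one neighbor in $Z$ with probability at least $1/(12d)$.

Fix $Z$ so that at least $N/(24d)$ vertices $b$ have exactly one neighbor in $Z$. For such $b$, let
$f_{i+1}(b)$ be the direction of the edge to this neighbor. Let $B_{i+1}$ consist of those $b$ for which
$M(b,f_{i+1}(b))$ takes its more frequent value, and let $A_{i+1}=A'$. Then (b) holds.

The function $f_{i+1}$ is definable from predicates for $A'$, $Z$ and $B_{i+1}$. Indeed,
$f_{i+1}(b)=a$ says that some $b'\in Z$ has the same values of $f_1,\dots,f_i$ as $b$, and that $a$ is
the only element of $A'$ on which $\varphi(b,\cdot)$ and $\varphi(b',\cdot)$ disagree.

To check (a), consider a new fiber on which $f_{i+1}=a$. Its traces on $A'$ are distinct by
construction. It is constant in column $a$, so a set $W\subseteq A'$ that it shatters avoids $a$. Each
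of its rows has a neighbor in the old fiber which differs from it, on $A'$, exactly at $a$. Hence the
old fiber shatters $W\cup\{a\}$, and so $|W|\le d-i-1$.

\emph{The dense graph.} Suppose that we stop at stage $i$ with the set $A'$. Choose $Q\subseteq B$ with
one row for each trace of $B$ on $A'$. By the definition of $\nu$, we have
$|Q|\le\max\{1,\nu|A'|\}\le|A|$. Let $f_0(b)$ be the row of $Q$ with the same trace on $A'$ as $b$. This
function is also definable.

The tuples $(f_0(b),\dots,f_i(b))$, for $b\in B_i$, have entries in $U=A\cup Q$, and $|U|\le2|A|$. If
$\nu_0$ is large enough, the number of distinct tuples is
\[
t(A')\;\ge\;\frac{\nu|A|}{2(48d^2\lambda)^d}\;\ge\;(d+1)\sqrt\nu\,|U| .
\]
Join two distinct elements of $U$ if they occur in a common tuple, and let $\Delta$ be the degeneracy
of this graph. To specify a tuple, give the position and value of its first entry in a degeneracy
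order. Each other entry then has at most $\Delta+1$ possible values. So there are at most
$(d+1)|U|(\Delta+1)^d$ tuples, and $\Delta+1\ge\nu^{1/(2d)}$. Let $H$ be a subgraph of minimum degree
$\Delta$.

For each edge of $H$, fix a triple $(b,j,j')$ such that the edge is $\{f_j(b),f_{j'}(b)\}$. Given a
spanning subgraph $H'$, let $P_{j,j'}$ be the set of $b$ for which $(b,j,j')$ is the triple of an edge
of $H'$. Then $H'$ is defined by
\[
\psi(z,z')\;=\;\bigvee_{0\le j<j'\le d}\exists b\,\Bigl(P_{j,j'}(b)\wedge
\{f_j(b),f_{j'}(b)\}=\{z,z'\}\Bigr),
\]
where we take $j<j'$ in every triple, and leave the predicates of unused stages empty.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:main}}

The upper bounds follow from Theorem~\ref{thm:matrix}, since $\ell$ is bounded on a monadically stable
class.

If $\F$ is monadically dependent, then the matrices of $\varphi$ have row and column VC dimension
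bounded by some $d$. Proposition~\ref{prop:dense} and Fact~\ref{fact:degree} give a formula $\psi$ with
$\Sk_\psi(n)=\Omega(\nu_\varphi(n)^{1/(2d)})$. This completes case 1.

For case 2, we use that a monadically dependent class is monadically stable whenever its adjacency
matrices contain only half-graphs of bounded order \cite{NOP21}. So here they contain half-graphs of
every order. Since $\F$ is hereditary, one of order $\lfloor n/2\rfloor$ occurs in a graph with at most
$n$ vertices. By Fact~\ref{fact:gt}, adjacency needs sketches of size $\Omega(\log n)$. A single formula
can switch between adjacency and $\psi$ using one more predicate. Its sketch size is at least the
larger of the two bounds, and hence at least their geometric mean.

For case 3, we use the theorem of Dreier, M\"ahlmann and Toru\'nczyk \cite{DMT24} that a hereditary
class which is not monadically dependent efficiently interprets all graphs. That is, there is a formula
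$\psi$ such that every $m$-vertex graph is defined by $\psi$ on a subset of the vertices of some
$G\in\F$ with $m^{O(1)}$ vertices. Fact~\ref{fact:degree}, applied to $K_m$, gives
$\Sk_\psi(n)=n^{\Omega(1)}$. \qed

\begin{proof}[Proof of Corollary~\ref{cor:main}]
Classes of structurally bounded expansion have constant-size first-order sketches by \cite{EHK22}.
Conversely, suppose that $\F$ has such sketches. Cases 2 and 3 of Theorem~\ref{thm:main} are excluded,
so $\F$ is monadically stable. By \cite[Corollary 2]{DGP26}, a monadically stable class has
structurally bounded expansion if every class transducible from it has linear neighborhood complexity.
It remains to check this condition.

A transduction first takes a fixed number $c$ of copies of a graph, linking the copies of each vertex.
It then colors the result, applies a formula, and passes to an induced subgraph. Let $\F'$ be the class
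obtained from $\F$ by the first step. A formula over $\F'$ translates into $c^2$ formulas over $\F$, so
it has constant-size sketches. Also, $\F'$ is monadically dependent. By Proposition~\ref{prop:dense}
and Fact~\ref{fact:degree}, every $\nu_\varphi$ is bounded on $\F'$. This is the required condition.

For the second item, suppose that $\F$ is monadically dependent. The bipartite graphs of the matrices
$M_\varphi(G)$ are transducible from $\F$, so they also form a monadically dependent class. By
\cite[Theorem 2]{DMM26}, the vertices of a graph in such a class have at most $|A|^{1+o(1)}$
neighborhoods in any set $A$. So $\nu_\varphi(n)=n^{o(1)}$, and Theorem~\ref{thm:main} gives
$\R_\varphi(n)=o(\log n)$. If $\F$ is not monadically dependent, case 3 and
Fact~\ref{fact:transcript} give $\R_\psi(n)=\Omega(\log n)$.
\end{proof}

\section{Small Distances}

Both remaining upper bounds come from one protocol. Like the sketch of \cite{EHK22}, it looks for the
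least vertex on a short path. It uses Lemma~\ref{lem:search} to avoid listing the candidates.

\subsection{A Protocol from a Vertex Order}

Fix $r$ and an order $\prec$ on $V(G)$. A vertex $q$ is \emph{weakly $r$-reachable} from $x$ if it is
the least vertex of some $x$--$q$ path of length at most $r$. Let $w$ be the largest number of vertices
that are weakly $r$-reachable from one vertex.

Let $X(z)$ be the set of vertices $q\preceq z$ joined to $z$ by a path of length at most $2r$ whose
inner vertices are all greater than $z$. The \emph{profile} of $x$ on $X(z)$ is the function
$q\mapsto\min\{\dist(x,q),r+1\}$. Let $P$ be the largest number of distinct profiles on a set $X(z)$.

\begin{lemma}\label{lem:hubs}
Deciding whether $\dist(x,y)\le r$ has cost $O(\log(wP))$.
\end{lemma}

\begin{proof}
Call $q$ a \emph{hub} of $x$ if $\dist(x,q)\le r$ and no shortest $x$--$q$ path contains a vertex less
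than $q$. Each vertex has at most $w$ hubs. If $\dist(x,y)\le r$, then the least vertex $q$ lying on any
shortest $x$--$y$ path is a hub of both $x$ and $y$, and $\dist(x,q)+\dist(q,y)\le r$.

Associate with $x$ the sequence of pairs $(q,\dist(x,q))$, over its hubs $q$ in increasing order. Let
$T$ be the tree of all prefixes of these sequences.

We claim that at most $P$ nodes of $T$ end at a given vertex $z$. Let $z$ be a hub of $x$, and consider
a path of length at most $r$ from $x$ to a vertex $q\preceq z$. The first vertex of this path that is at
most $z$ lies in $X(z)$, as we see by joining the path to a shortest $x$--$z$ path. So the profile of
$x$ on $X(z)$ determines $\min\{\dist(x,q),r+1\}$ for every $q\preceq z$. It then also determines which
of these $q$ are hubs of $x$: they are the vertices within distance $r$ for which no $q'\prec q$
satisfies $\dist(x,q')+\dist(q',q)=\dist(x,q)$. This proves the claim.

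Bob marks each node whose last pair $(z,i)$ is such that $z$ is a hub of $y$ and $i+\dist(z,y)\le r$.
Then $\dist(x,y)\le r$ if and only if Alice's sequence has a marked prefix. There are at most $wP$
marked nodes. Together with their ancestors and the root, they form a set $S$ of at most $1+w^2P$
nodes. Bob finds the longest prefix of Alice's sequence in $S$ by Lemma~\ref{lem:search}, and checks
whether it has a marked ancestor.
\end{proof}

The quantities $w$ and $P$ do not increase when $r$ decreases, so the same bound holds for all smaller
thresholds.

\subsection{Monotone Classes}

\begin{proof}[Proof of Theorem~\ref{thm:monotone}]
If $\F$ is not nowhere dense, then for some $r'$ it contains every clique as a depth-$r'$ topological
minor. By monotonicity $\nabla_{r'}(n)=n^{\Omega(1)}$, and the trivial protocol gives the upper bound.

Now let $\F$ be nowhere dense. The weak $2r$-coloring number of a graph is bounded by a polynomial,
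depending only on $r$, in the largest average degree of its depth-$2r$ topological minors
\cite{NO12,GKR18}. So there is an order in which $w$ and all $|X(z)|$ are at most
$(2+\nabla_{2r}(n))^{O_r(1)}$. Nowhere dense classes are monadically stable \cite{AA14}, so the
relations $\dist\le i$ with $i\le r$ have VC dimension at most some constant $d$. By
Fact~\ref{fact:sauer}, $P\le\max_z(|X(z)|+1)^{d(r+1)}$. Now apply Lemma~\ref{lem:hubs}.

For the lower bound, we argue as in \cite{EHK22}. Take a depth-$r$ topological minor of average degree
$\nabla_r(n)$. For some $k\le2r$, at least a $1/(2r+1)$ fraction of its edges are subdivided exactly
$k$ times. These edges contain a graph $H$ of minimum degree at least $\nabla_r(n)/(4r+2)$. The
$k$-subdivision of each spanning subgraph of $H$ belongs to $\F$, and in it distance at most $k+1$
between distinct original vertices means adjacency. Facts~\ref{fact:degree} and~\ref{fact:transcript}
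give the bound.

The last assertion follows because $\F$ is nowhere dense if and only if $\nabla_r(n)=n^{o(1)}$ for
every $r$ \cite{NO12}.
\end{proof}

\subsection{Minor-Free Graphs}

\begin{proof}[Proof of Theorem~\ref{thm:minor}]
Van den Heuvel et al.\ \cite{HOQ17} bound the weak and the strong coloring numbers of a
$K_t$-minor-free graph using the same order, which lists the parts of a connected flat decomposition in
turn. For this order, their bounds give
\[
w\le\binom{r+t-2}{t-2}(t-3)(2r+1)
\qquad\text{and}\qquad
|X(z)|\le(t-1)(t-3)(4r+1).
\]
To count profiles, we use a standard device. Attach a pendant path of length $r$ to each vertex of
$X(z)$. The graph remains $K_t$-minor-free. The profile of $x$ is determined by the trace of its
radius-$r$ ball on the $(r+1)|X(z)|$ vertices of these paths.

Balls in $K_t$-minor-free graphs have VC dimension at most $t-1$ \cite{CEV07,BT15}. So
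$P\le\max_z((r+1)|X(z)|+1)^{t-1}$. Thus $wP\le(tr)^{O(t)}$, and Lemma~\ref{lem:hubs} gives the upper
bound. Planar graphs are covered by $t=5$.

Soko{\l}owski \cite{Sok21} constructs half-graphs in the relation $\dist\le r$. They have order
$2^{r^{\Omega(t)}}$ in $K_t$-minor-free graphs, for fixed large $t$ and growing $r$, and order
$2^{\Omega(r)}$ in planar graphs. Facts~\ref{fact:gt} and~\ref{fact:transcript} give the lower bounds.
\end{proof}

\begin{thebibliography}{MNSW98}\small
\bibitem[AA14]{AA14} H. Adler and I. Adler. Interpreting nowhere dense graph classes as a classical
notion of model theory. \emph{European J. Combin.}, 2014.
\bibitem[BEG+18]{BEG18} P. Bille, M. B. Ettienne, R. Grossi, I. L. G{\o}rtz and E. Rotenberg.
Compressed communication complexity of longest common prefixes. arXiv:1806.03102.
\bibitem[BH08]{BH08} M. Ben-Or and A. Hassidim. The Bayesian learner is optimal for noisy binary search
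(and pretty good for quantum as well). \emph{FOCS}, 2008.
\bibitem[BPS09]{BPS09} S. Ben-David, D. P\'al and S. Shalev-Shwartz. Agnostic online learning.
\emph{COLT}, 2009.
\bibitem[BT15]{BT15} N. Bousquet and S. Thomass\'e. VC-dimension and Erd\H{o}s--P\'osa property.
\emph{Discrete Math.}, 2015.
\bibitem[CEV07]{CEV07} V. Chepoi, B. Estellon and Y. Vax\`es. Covering planar graphs with a fixed
number of balls. \emph{Discrete Comput. Geom.}, 2007.
\bibitem[DEM+24]{DEM24} J. Dreier, I. Eleftheriadis, N. M\"ahlmann, R. McCarty, M. Pilipczuk and
S. Toru\'nczyk. First-order model checking on monadically stable graph classes. \emph{FOCS}, 2024.
\bibitem[DGP26]{DGP26} J. Dreier, J. Gajarsk\'y and M. Pilipczuk. Efficient reversal of transductions
of sparse graph classes. arXiv:2601.14906.
\bibitem[DMM+26]{DMM26} J. Dreier, N. M\"ahlmann, R. McCarty, M. Pilipczuk and S. Toru\'nczyk.
Neighborhood complexity and radius-1 merge-width in monadically dependent graph classes.
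arXiv:2607.10941.
\bibitem[DMT24]{DMT24} J. Dreier, N. M\"ahlmann and S. Toru\'nczyk. Flip-breakability: a combinatorial
dichotomy for monadically dependent graph classes. \emph{STOC}, 2024. arXiv:2403.15201.
\bibitem[EHK22]{EHK22} L. Esperet, N. Harms and A. Kupavskii. Sketching distances in monotone graph
classes. arXiv:2202.09253.
\bibitem[GKR+18]{GKR18} M. Grohe, S. Kreutzer, R. Rabinovich, S. Siebertz and K. Stavropoulos. Coloring
and covering nowhere dense graphs. \emph{SIAM J. Discrete Math.}, 2018.
\bibitem[Hau95]{Hau95} D. Haussler. Sphere packing numbers for subsets of the Boolean $n$-cube with
bounded Vapnik--Chervonenkis dimension. \emph{J. Combin. Theory Ser. A}, 1995.
\bibitem[HLW94]{HLW94} D. Haussler, N. Littlestone and M. Warmuth. Predicting $\{0,1\}$-functions on
randomly drawn points. \emph{Inform. and Comput.}, 1994.
\bibitem[Hod81]{Hod81} W. Hodges. Encoding orders and trees in binary relations. \emph{Mathematika},
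1981.
\bibitem[HOQ+17]{HOQ17} J. van den Heuvel, P. Ossona de Mendez, D. Quiroz, R. Rabinovich and
S. Siebertz. On the generalised colouring numbers of graphs that exclude a fixed minor.
\emph{European J. Combin.}, 2017.
\bibitem[HWZ22]{HWZ22} N. Harms, S. Wild and V. Zamaraev. Randomized communication and implicit graph
representations. \emph{STOC}, 2022.
\bibitem[MNSW98]{MNSW98} P. B. Miltersen, N. Nisan, S. Safra and A. Wigderson. On data structures and
asymmetric communication complexity. \emph{J. Comput. System Sci.}, 1998.
\bibitem[NO12]{NO12} J. Ne\v{s}et\v{r}il and P. Ossona de Mendez. \emph{Sparsity: Graphs, Structures,
and Algorithms}. Springer, 2012.
\bibitem[NOP+21]{NOP21} J. Ne\v{s}et\v{r}il, P. Ossona de Mendez, M. Pilipczuk, R. Rabinovich and
S. Siebertz. Rankwidth meets stability. \emph{SODA}, 2021.
\bibitem[Sok21]{Sok21} M. Soko{\l}owski. Bounds on half graph orders in powers of sparse graphs.
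arXiv:2103.06218.
\bibitem[Wel88]{Wel88} E. Welzl. Partition trees for triangle counting and other range searching
problems. \emph{SoCG}, 1988.
\end{thebibliography}

\end{document}
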